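\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ev}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\mc}{\mathcal}
\newcommand{\tL}{\widetilde L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Absence of flat bands in acoustic and photonic crystals of spherical resonators at arbitrary contrast}
\author{Claude}
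\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that periodic acoustic crystals of spherical resonators have purely absolutely continuous spectrum in every dimension $d\ge3$. The same holds for the three-dimensional Maxwell operator with discontinuous permittivity and permeability, apart from its kernel of static fields. The lattice, the number, positions and radii of the disjoint spheres, and the material contrasts are arbitrary. No symmetry is assumed and all frequencies are covered. The results also apply to multilayers with arbitrary smooth corrugations and to resonators that are spherical only in a thin equatorial belt. They follow from a resolvent estimate at complex quasimomentum for a principal coefficient with jumps. Kelvin reflection turns each closed interface into a nonlocal transmission condition on a plane, which is controlled by conformal invariance. A wave packet decomposition then reduces the crystal to scalar Riemann--Hilbert problems.
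\end{abstract}

\section{Introduction}

Resonator crystals are made of homogeneous materials separated by sharp interfaces. At high contrast their Bloch bands are approximated by the eigenvalues of capacitance matrices, both in the subwavelength regime \cite{bubbly} and at Fabry--P\'erot frequencies \cite{fabry2,fabry23}. These eigenvalues need not depend on the quasimomentum. Ammari, Li, Liu and Shao \cite{fabry2} show that, in a one-dimensional chain, they are constant as soon as one interval of the cell is nonresonant. They point out that this does not make the exact bands flat. In one dimension, flatness is excluded by the dispersion relation $\operatorname{tr}A(k;\delta)=2\cos(\alpha L)$. No such formula exists in three dimensions. The question whether a crystal can have an exactly flat band, and hence trap waves without any defect, is the absolute continuity problem for periodic operators; see \cite[Section~6]{kuchment} and \cite{kuchmentPC}.

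Thomas \cite{thomas} solved this problem for periodic potentials by making the quasimomentum complex. His method was extended to magnetic potentials by Sobolev \cite{sobolev}, to potentials carried by hypersurfaces by Suslina and Shterenberg \cite{SS}, and to smooth isotropic Maxwell operators by Morame \cite{morame}. These results do not allow a jump in the principal coefficient. For variable principal coefficients in dimension $d\ge3$, absolute continuity is known for scalar operators with a mirror symmetry \cite{friedlander,TF}. For merely bounded coefficients, Armstrong, Kuusi and Smart \cite{AKS} exclude flat bands near the bottom of the spectrum. Fu and Huang \cite{FH} recently excluded them for the coefficient $A+sI$ with $s$ outside a countable set, but this does not decide any given value of $s$. Some structure is necessary, since Filonov \cite{filonov} constructed H\"older coefficients with a flat band. To our knowledge, the problem has remained open for a general periodic array of spherical bubbles and for a lattice of dielectric balls.

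In this paper we solve it for these media. We prove that every periodic arrangement of disjoint, possibly nested, spherical interfaces gives purely absolutely continuous spectrum at every contrast. Theorem~\ref{thm:acoustic} treats acoustic waves in dimension $d\ge3$, with an arbitrary bounded measurable bulk modulus. Theorem~\ref{thm:maxwell} treats the full Maxwell system, in which both coefficients may jump. The spherical shape is needed only where an interface is tangent to one fixed lattice vector. The theorems therefore also cover layered media with arbitrary smooth periodic corrugations, with or without resonators between the layers.

Both theorems follow from one estimate. Let $\ev$ be a lattice vector of length one and let $\nabla_\tau=\nabla+\tau\ev$. We show that
\[
 \tau\|v\|_{L^2}+\|\nabla v\|_{L^2}\le C\|\nabla_\tau\cdot a\nabla_\tau v\|_{L^2}
\]
for large $\tau$ and all $v$ that change sign under translation by $\ev$; Theorem~\ref{thm:estimate} gives a stronger form. The power of $\tau$ is the same as for the Laplacian. The Carleman estimates available at a jump, such as \cite{LR}, use convexified weights whose gradient is transversal to the interface. Here the weight is linear, and every closed interface is somewhere tangent to its gradient.

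The proof removes each interface by adding to the field a reflected copy of itself. The exponential weight allows only reflections that carry values upwards. The upper and lower halves of a sphere must therefore be treated differently, and the two resulting functions do not match on the equatorial plane. Their Cauchy data are related by $I+\rho\mc K$, where $\mc K$ is the Kelvin transform and $\rho\in(-1,1)$ measures the contrast. On these data $\mc K$ is unitary, so every compression of $I+\rho\mc K$ is invertible. This is why no restriction on the contrast appears. As $\tau\to\infty$, the matching condition reduces to multiplication by the positive number $1-\rho^2$ across the equatorial disc. We show that positive factors cannot compensate for the change of sign over one period.

Several ingredients are classical. The reduction to complex quasimomentum is due to Thomas. Reflection in a sphere is Kelvin's method of images, which was combined with exponentially growing solutions by Isakov \cite{isakov}. The removal of a first-order term by a Cauchy--Riemann equation in two-dimensional planes follows the idea used in \cite{sobolev} for magnetic potentials. The new ingredients are the equatorial transmission problem, its uniform analysis, and the resulting estimate across discontinuities.

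Section~\ref{sec:form} describes the media, and Section~\ref{sec:flat} recalls the reduction to complex quasimomentum. Section~\ref{sec:unfold} removes the interfaces. Section~\ref{sec:estimate} proves the main estimate, and Section~\ref{sec:ac} deduces absolute continuity. Section~\ref{sec:conclusion} lists what remains open.

\section{Problem formulation}\label{sec:form}

Let $d\ge3$, $n=d-1$, and let $\Lambda\subset\R^d$ be a lattice of full rank. After a rotation and a dilation, $\ev=(1,0,\dots,0)$ is a primitive vector of $\Lambda$. We write $x=(t,y)\in\R\times\R^n$ and regard $t$ as the height. We consider two kinds of domains $D_j$, with boundaries $\Gamma_j$.
\begin{itemize}
\item A \emph{capsule} with centre $x_j=(t_j,y_j)$ and radius $R_j$ is a domain
\[
 D_j=\{|y-y_j|<R_j,\ \psi_j^-(y)<t<\psi_j^+(y)\}.
\]
Here $\psi_j^-<t_j<\psi_j^+$ are smooth in the disc $|y-y_j|<R_j$, and $\psi_j^\pm=t_j\pm(R_j^2-|y-y_j|^2)^{1/2}$ near its boundary. The \emph{equator} is $\Gamma_j\cap\{t=t_j\}$. Every ball is a capsule.
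\item A \emph{sheet} is the graph $\Gamma_j=\{t=\psi_j(y)\}$ of a smooth bounded function on $\R^n$. In this case $D_j$ is the region above it.
\end{itemize}

\begin{definition}\label{def:adm}
Let $\{\Gamma_j\}$ be a locally finite, $\Lambda$-invariant family of pairwise disjoint capsule boundaries and sheets, and let $\Gamma=\bigcup_j\Gamma_j$. A function $a$ is \emph{admissible} if $a=b^2a_0$, where $a_0$ and $b$ are positive and $\Lambda$-periodic, $a_0$ is constant on each component of $\R^d\setminus\Gamma$, and $b\in C^2(\R^d)$.
\end{definition}

There are finitely many interfaces modulo $\Lambda$. By compactness, they are uniformly separated and uniformly smooth, and the sheets are uniformly transversal to $\ev$. Capsules may be nested. If all interfaces are spheres, the definition places no condition on the lattice, and disjointness is the only condition on the centres and radii.

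Let $a$ be admissible, and let $w$ be measurable, $\Lambda$-periodic, and bounded above and below by positive constants. The acoustic operator with density $1/a$ and bulk modulus $1/w$ is
\[
 \mc A=-w^{-1}\nabla\cdot a\nabla\quad\text{in }L^2(\R^d,w\dd x),
\]
defined by the form $\int a|\nabla u|^2$ on $H^1(\R^d)$. For $d=3$ and admissible $\varepsilon,\mu$, the Maxwell operator
\[
 \mc M(E,H)=(\ii\varepsilon^{-1}\nabla\times H,\ -\ii\mu^{-1}\nabla\times E)
\]
is self-adjoint on $H(\operatorname{curl})^2$ for the energy $\int\varepsilon|E|^2+\mu|H|^2$. Its kernel consists of the curl-free fields. The orthogonal complement of the kernel is given by $\nabla\cdot(\varepsilon E)=\nabla\cdot(\mu H)=0$.

\begin{example}\label{ex:res}
Let the $D_j$ be disjoint balls. Take $a=w=1$ outside them, and $a=1/\delta_j$, $w=r_j^2/\delta_j$ in $D_j$. Then $\mc Au=k^2u$ is the Helmholtz equation with wavenumber $k$ outside and $r_jk$ in $D_j$, with $u$ continuous and $\partial_\nu u|_{\rm in}=\delta_j\partial_\nu u|_{\rm out}$. This is the resonator model of \cite{bubbly,fabry23} for spherical resonators, here with arbitrary $\delta_j,r_j>0$. Flat sheets give the layered media of \cite{fabry2}.
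\end{example}

\section{Characterization of flat bands}\label{sec:flat}

A function is \emph{antiperiodic} if $v(t+1,y)=-v(t,y)$. Let $\mc L^2$ and $\mc H^1$ be the spaces of antiperiodic functions in $L^2_{\rm loc}$ and $H^1_{\rm loc}$ whose norms over $(0,1)\times\R^n$ are finite. Norms of antiperiodic functions are always taken over this slab, and $\|\cdot\|$ denotes an $L^2$ norm. Set
\[
 \nabla_\tau=\nabla+\tau\ev,\qquad L_\tau=\nabla_\tau\cdot a\nabla_\tau,\qquad P_\tau=(\partial_t+\tau)^2+\Delta_y .
\]
The following reduction is standard \cite{thomas,kuchment}. We recall the proof to show that it needs no regularity of the coefficients.

\begin{proposition}\label{prop:floquet}
\textup{(i)} If $\mc A$ is not purely absolutely continuous, there is $\lambda\ge0$ such that, for every $\tau\in\R$, the equation $L_\tau v+\lambda wv=0$ has a nonzero solution in $\mc H^1$.

\textup{(ii)} If $\mc M$ is not purely absolutely continuous on $(\ker\mc M)^\perp$, there is $\omega\in\R\setminus\{0\}$ such that, for every $\tau\in\R$, the system
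\begin{equation}\label{eq:maxwell}
 \nabla_\tau\times E=\ii\omega\mu H,\qquad \nabla_\tau\times H=-\ii\omega\varepsilon E
\end{equation}
has a nonzero solution in $\mc L^2$.
\end{proposition}

\begin{proof}
For $\alpha\in\mathbb C^d$, define the fibre operators on $\R^d/\Lambda$ by replacing $\nabla$ with $\nabla+\ii\alpha$. The map $(\nabla+\ii\alpha)\cdot a(\nabla+\ii\alpha)+\lambda w$ from $H^1$ to $H^{-1}$ is Fredholm of index zero. The same is true of $\mc M(\alpha)-\omega$ from $H(\operatorname{curl})^2$ to $L^2$, for real $\omega\ne0$. Indeed, suppose that $(E_l,H_l)\rightharpoonup0$ in $H(\operatorname{curl})^2$ and that the images tend to zero. Applying $(\nabla+\ii\alpha)\cdot$ shows that $\nabla\cdot(\varepsilon E_l)$ and $\nabla\cdot(\mu H_l)$ tend to zero in $H^{-1}$. By the div--curl lemma, $E_l,H_l\to0$ in $L^2$, and hence in $H(\operatorname{curl})$. The map is thus semi-Fredholm for all $\alpha$. Its index is constant, and it is zero for real $\alpha$.

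For real $\alpha$, the fibre spectra are therefore discrete, away from zero in case (ii). Locally, the eigenvalues are the roots of a monic polynomial with real-analytic coefficients. They are real-analytic outside the closed null set where the number of distinct roots is not maximal. Under a nonconstant real-analytic function on a ball, null sets have null preimages. If absolute continuity fails, some $\lambda$, or some $\omega\ne0$, is consequently an eigenvalue for all $\alpha$ in a real ball.

The set where an analytic Fredholm family of index zero is not invertible is analytic. It is therefore all of $\mathbb C^d$. The Floquet transform for the group $\Lambda/\Z\ev$ writes each antiperiodic problem as the direct integral of the fibres with $\alpha=(\pi-\ii\tau,\alpha')$ and $\alpha'$ real. Every fibre has a nontrivial kernel, and hence so does the direct integral.
\end{proof}

From now on $\tau$ is large. The constants $C,c>0$ depend only on the medium, unless a subscript indicates otherwise. We put
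\[
 |v|_\tau=\tau|v|+|\nabla v|,\qquad \|v\|_1=\bigl\||v|_\tau\bigr\|,\qquad \Gamma^r=\{x:\dist(x,\Gamma)<r\},
\]
and denote by $\|\cdot\|_{-1}$ the norm dual to $\|\cdot\|_1$. Thus $\|f\|_{-1}\le\tau^{-1}\|f\|$ and $\|\nabla_\tau\cdot f\|_{-1}\le C\|f\|$. Let $\delta_\Gamma$ be the surface measure. The trace inequality in $\Gamma^{1/\tau}$ gives, for bounded $\phi$,
\begin{equation}\label{eq:trace}
 \|\phi v\delta_\Gamma\|_{-1}\le C\tau^{-1}\|\phi\|_\infty\bigl\||v|_\tau\bigr\|_{L^2(\Gamma^{1/\tau})}.
\end{equation}

\section{Unfolding of the interfaces}\label{sec:unfold}

In this section, we replace a solution of the transmission problem by a function that solves a constant-coefficient equation away from the equatorial planes. Until Theorem~\ref{thm:estimate}, we assume that $a=a_0$ is piecewise constant.

\subsection{Reflections}

Let $\nu$ be the outward normal of $D_j$, and let $a_j^{\rm in},a_j^{\rm out}$ be the values of $a$ on the two sides of $\Gamma_j$. Set
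\[
 \rho_j=\frac{a_j^{\rm out}-a_j^{\rm in}}{a_j^{\rm out}+a_j^{\rm in}}\in(-1,1).
\]
Choose a smooth periodic function $\kappa$ on $\Gamma$ that equals $1/R_j$ near the equator of each capsule. For $x=x_0+s\nu(x_0)$ with $x_0\in\Gamma_j$ and $s$ small, define
\[
 s^*=-\frac{s}{1+\kappa(x_0)s},\qquad x^*=(t^*,y^*)=x_0+s^*\nu(x_0),\qquad
 \mc K_ju(x)=(1+\kappa(x_0)s)^{2-d}u(x^*).
\]
We use these maps on thin, pairwise disjoint collars $N_j=\{|s-s^*|<s_0\}$, where they are involutions. Near an equator, $x^*$ is the inverse of $x$ in the sphere $|x-x_j|=R_j$ and $\mc K_j$ is the Kelvin transform. There,
\begin{equation}\label{eq:kelvin}
 \Delta\mc K_ju=(R_j/|x-x_j|)^4\,\mc K_j\Delta u .
\end{equation}
Since $t-t^*=(s-s^*)\,\ev\cdot\nu$, we have in $N_j$
\begin{equation}\label{eq:height}
 |t-t^*|\ge c\dist(x,\Gamma_j)\,|t-t_j|\ \text{ for a capsule},\qquad
 |t-t^*|\ge c\dist(x,\Gamma_j)\ \text{ for a sheet}.
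\end{equation}
Let $N_j^\uparrow=\{x\in N_j:t>t^*\}$, and let $N_j^\downarrow$ be its mirror image.

For a capsule, define the piecewise constant functions $m_j$ on $\R^d$ and $k_j$ on $N_j$ by the following table. For a sheet, use the last two columns at all heights.
\begin{center}
\begin{tabular}{ccccc}
\toprule
 & outside, $t>t_j$ & inside, $t>t_j$ & inside, $t<t_j$ & outside, $t<t_j$\\
\midrule
$m_j$ & $1$ & $(1+\rho_j)^{-1}$ & $1-\rho_j$ & $1$\\
$k_j$ & $-\rho_j/(1+\rho_j)$ & $0$ & $\rho_j/(1-\rho_j)$ & $0$\\
\bottomrule
\end{tabular}
\end{center}
In both cases, $k_j$ vanishes outside $N_j^\uparrow$. The reflections are adapted to the operator
\[
 \tL u=\nabla\cdot(a\nabla u)+\tfrac{d-2}{2}(a^{\rm out}-a^{\rm in})\kappa\,u\,\delta_\Gamma .
\]
The added surface term will be removed in Theorem~\ref{thm:estimate}.

\begin{lemma}\label{lem:reflect}
Let $u\in H^1$ have compact support in $N_j$, and let $\tL u\in L^2$. If $\Gamma_j$ is a sheet, then $m_j(u+k_j\mc K_ju)\in H^2(\R^d)$. If $D_j$ is a capsule, there is $U\in H^2(\R^d)$, supported in $\supp u\cup(\supp u)^*$, such that
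\[
 m_j(u+k_j\mc K_ju)=\begin{cases}U,&t>t_j,\\ (I+\rho_j\mc K_j)U,&t<t_j.\end{cases}
\]
\end{lemma}

\begin{proof}
We omit $j$ and put $\mc B=\partial_\nu+\frac{d-2}2\kappa$. By elliptic regularity, $u$ is in $H^2$ on each side of the interface. Since $\tL u$ has no surface part, $(1-\rho)\mc Bu|_{\rm in}=(1+\rho)\mc Bu|_{\rm out}$. On the interface we also have $\mc Ku=u$ and $\mc B\mc Ku|_{\rm in}=-\mc Bu|_{\rm out}$. Let $U'$ equal $u$ outside and $(1-\rho)u+\rho\mc Ku$ inside. Then $U'$ and $\mc BU'$ are continuous, so $U'\in H^2(\R^d)$. This proves the claim for a sheet. For a capsule, take $U=(1-\rho^2)^{-1}(I-\rho\mc K)U'$. It equals $u/(1+\rho)$ inside and $u-\frac{\rho}{1+\rho}\mc Ku$ outside, and $(I+\rho\mc K)U=U'$.
\end{proof}

\subsection{The equatorial transmission problem}

Let $D_y=-\ii\nabla_y$ and $X=|D_y|-\tau$. The subscripts $+$ and $-$ denote traces on a horizontal plane from above and from below. Unless stated otherwise, derivatives of functions with jumps are taken piecewise. We write $\|h\|_{L^2_yL^4_t}^2=\int\|h(\cdot,y)\|_{L^4}^2\dd y$.

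\begin{lemma}\label{lem:local}
Fix $R>0$ and $\rho\in(-1,1)$. Let $\mc K$ be the Kelvin transform in $|x|=R$, and fix a closed spherical shell $S\not\ni0$ that is invariant under the inversion. For $U\in H^2(\R^d)$ supported in $S$, set
\[
 V=\begin{cases}\e^{-\tau t}U,&t>0,\\ \e^{-\tau t}(I+\rho\mc K)U,&t<0,\end{cases}
 \qquad f=P_\tau V,\qquad F=2\tau V+\partial_tV .
\]
Then, for $1\le M\le\tau$ and with traces taken at $t=0$,
\begin{align}
 \bigl\||V|_\tau\bigr\|_{L^2_yL^4_t}+\|F\|+\|F_+\|+\|F_-\|&\le C\|f\|,\label{eq:loc1}\\
 \tau^{1/2}\|\partial_tV\|+M^{1/2}\|\one_{|X|>M}F\|&\le C\|f\|.\label{eq:loc2}
\end{align}
If $\zeta\in C^\infty(\R^n)$ vanishes near $|y|=R$, then
\begin{equation}\label{eq:loc3}
 \Bigl\|\one_{|X|\le\sqrt\tau}\,\zeta\bigl(F_--(1-\rho^2\one_{|y|<R})F_+\bigr)\Bigr\|\le C_\zeta\tau^{-1/2}\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
Put $p=(\partial_t+\tau+|D_y|)V$ and $q=(\partial_t+\tau-|D_y|)V$. For $t\ne0$,
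\begin{equation}\label{eq:ode}
 (\partial_t-X)p=f,\qquad (\partial_t+\tau+|D_y|)q=f .
\end{equation}
All these functions vanish outside a fixed interval of $t$. A hat denotes the Fourier transform in $y$, and we identify $X$ with its symbol $|\xi|-\tau$.

\medskip\noindent\textbf{Step 1: The Cauchy data.}
Integrating \eqref{eq:ode} from the ends of the support to $t=0$ gives
\begin{equation}\label{eq:half}
 |\hat p_\pm(\xi)|\le C(1+|X|)^{-1/2}\|\hat f(\cdot,\xi)\|_{L^2_t}\quad\text{if }\pm X\ge0,
 \qquad \|q_-\|\le C\|f\|.
\end{equation}
Let $\Pi=\one_{X\le0}$, and let $\|h\|_*=\||D_y|^{-1/2}h\|$ be the norm of $\dot H^{-1/2}(\R^n)$. Then
\begin{equation}\label{eq:star}
 \|(I-\Pi)p_+\|_*+\|\Pi p_-\|_*\le C\tau^{-1/2}\|f\|.
\end{equation}
For $|\xi|\ge1$, this follows from \eqref{eq:half} and $|\xi|(1+|X|)\ge\tau$. For $|\xi|\le1$, we use in addition that $\|\hat f(\cdot,\xi)\|_{L^2_t}\le C\|f\|$ by compact support, and that $|\xi|^{-1}$ is locally integrable since $n\ge2$.

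The inversion preserves the plane $t=0$. On this plane, $\mc K$ acts on values by $K_0$ and on $t$-derivatives by $K_1$, where
\[
 K_0h(y)=(R/|y|)^{n-1}h(y^*),\qquad K_1h(y)=(R/|y|)^{n+1}h(y^*).
\]
The kernel of $|D_y|^{-1}$ is a multiple of $|y-z|^{1-n}$, and $|y^*-z^*|=R^2|y-z|/(|y||z|)$. A change of variables gives the conformal identities $|D_y|^{-1}K_1=K_0|D_y|^{-1}$ and $\langle K_1h,K_0h'\rangle=\langle h,h'\rangle$. Hence $K_1$ is a unitary involution of $\dot H^{-1/2}$, and $|D_y|K_0=K_1|D_y|$. The traces $p_+$ and $q_+$ are those of $\partial_tU\pm|D_y|U$, and they belong to $\dot H^{-1/2}$. Consequently,
\begin{equation}\label{eq:match}
 p_-=(I+\rho K_1)p_+,\qquad q_-=(I+\rho K_1)q_+ .
\end{equation}
The first relation gives $p_+=(I-\Pi)p_++\Pi p_--\rho\Pi K_1p_+$. By \eqref{eq:star},
\[
 (1-|\rho|)\|p_+\|_*\le C\tau^{-1/2}\|f\|.
\]
Since $\|\Pi p_+\|\le\tau^{1/2}\|p_+\|_*$, this and \eqref{eq:half} yield $\|p_+\|\le C\|f\|$.

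Let $S_0=S\cap\{t=0\}$. The operator $K_1$ is bounded on $L^2(S_0)$, and $(1-\rho^2)q_+=(I-\rho K_1)q_-$. Thus $\|q_+\|_{L^2(S_0)}\le C\|f\|$. At $t=0$, the function $\partial_tU=(p_++q_+)/2$ is supported in $S_0$, so its norm is at most $C\|f\|$. The same bound follows for $|D_y|U=p_+-\partial_tU$, and for $U$ by Poincar\'e's inequality. The Cauchy data of $U$, and hence those of $\mc KU$, are therefore bounded by $C\|f\|$ in $H^1\times L^2$. In particular,
\[
 \|p_\pm\|+\|q_\pm\|\le C\|f\|.
\]

\medskip\noindent\textbf{Step 2: Estimates off the plane.}
In the sense of distributions on $\R$, the equations \eqref{eq:ode} have the additional sources $(p_+-p_-)\delta_0$ and $(q_+-q_-)\delta_0$. For each $\xi$, integrate in the direction in which the homogeneous solution decays. This gives
\[
 |\hat p(t,\xi)|\le\int\e^{-|X||t-t'|}|\hat f(t',\xi)|\dd t'+\e^{-|X||t|}|\hat p_+-\hat p_-|,
\]
and the same bound for $q$ with $\tau$ in place of $|X|$. Therefore
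\begin{equation}\label{eq:pq}
 \sup_t\|p(t,\cdot)\|+M^{1/2}\|\one_{|X|>M}p\|+\tau^{1/2}\|q\|\le C\|f\|.
\end{equation}
From $V_-=\int_{-\infty}^0\e^{(\tau+|D_y|)t}p\dd t$ and $V_-=(I+\rho K_0)V_+$, we obtain $\tau\|V_\pm\|\le C\|f\|$.

Now take the Fourier transform in $t$ as well, with dual variable $\xi_0$. The symbols in \eqref{eq:ode} have modulus at least $|\xi_0|$, and $|\xi_0|^{-3/2}$ is integrable at infinity. Hence $p$ and $q$ are bounded by $C\|f\|$ in $L^2_yH^{1/4}_t$. So is
\[
 \tau V=\tau(\partial_t+\tau+|D_y|)^{-1}\bigl(p+(V_+-V_-)\delta_0\bigr).
\]
Since $2|D_y|V=p-q$, $2(\partial_t+\tau)V=p+q$ and $H^{1/4}(\R)\subset L^4(\R)$, we obtain \eqref{eq:loc1}.

Multiply $f=P_\tau V$ by $\partial_t\overline V$, take the real part, and integrate over both half-spaces. The boundary terms are $O(\|f\|^2)$, so
\[
 2\tau\|\partial_tV\|^2\le\|f\|\|\partial_tV\|+C\|f\|^2 .
\]
Together with \eqref{eq:pq} and $F=p+q-\partial_tV$, this proves \eqref{eq:loc2}.

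\medskip\noindent\textbf{Step 3: The limiting jump.}
Since $F_\pm$ are supported in $S_0$, we may assume that $\zeta=\zeta_{\rm o}+\zeta_{\rm i}$, with terms compactly supported in $\{|y|>R\}$ and $\{0<|y|<R\}$, respectively. By \eqref{eq:match},
\begin{equation}\label{eq:two}
 \zeta_{\rm o}(p_--p_+)=\rho\,\zeta_{\rm o}K_1p_+,\qquad
 \zeta_{\rm i}\bigl(p_--(1-\rho^2)p_+\bigr)=\rho\,\zeta_{\rm i}K_1p_- .
\end{equation}
Put $Q=\one_{|X|\le\sqrt\tau}$. We claim that, for a small constant $c_\zeta>0$, the operators
\[
 Q\zeta_{\rm o}K_1\one_{X\le c_\zeta\tau}\qquad\text{and}\qquad Q\zeta_{\rm i}K_1\one_{X\ge-c_\zeta\tau}
\]
have norm $O(\tau^{-1})$ on $L^2$. Their kernels from frequency $\xi$ to frequency $\xi'$ are integrals in $y$ with a fixed amplitude in $C_c^\infty$ and with phase $\xi\cdot y^*-\xi'\cdot y$. We have $|\nabla_y(\xi\cdot y^*)|=R^2|\xi|/|y|^2$ and $||\xi'|-\tau|\le\sqrt\tau$. In both cases, the gradient of the phase is therefore bounded below by a multiple of $\tau+|\xi|$. Repeated integration by parts bounds the Hilbert--Schmidt norms and proves the claim.

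By \eqref{eq:half}, the remaining parts $\one_{X>c_\zeta\tau}p_+$ and $\one_{X<-c_\zeta\tau}p_-$ have norm at most $C_\zeta\tau^{-1/2}\|f\|$. Since $\zeta_{\rm o}K_1$ and $\zeta_{\rm i}K_1$ are bounded on $L^2$, \eqref{eq:two} gives \eqref{eq:loc3} with $p_\pm$ in place of $F_\pm$. Finally, $F_\pm=p_\pm-XV_\pm$. The commutator $[\zeta,X]$ is bounded uniformly in $\tau$, so $\|Q\zeta XV_\pm\|\le C_\zeta\sqrt\tau\|V_\pm\|\le C_\zeta\tau^{-1/2}\|f\|$.
\end{proof}

With $\rho=0$ and after a translation, the lemma applies to every $V\in H^2(\R^d)$ supported in a ball of fixed radius.

\subsection{The unfolded field}\label{sec:field}

Let $m_0>0$ be constant between consecutive sheets and be multiplied by $1-\rho_j$ when the sheet $\Gamma_j$ is crossed upwards. Put $m=m_0\prod_jm_j$, where the product is over the capsules. Then $m(t+1,y)=\e^\beta m(t,y)$ for some $\beta\in\R$, with $\beta=0$ if there are no sheets. Only finitely many sheets meet the slab $0\le t\le1$, so $\bar m=\e^{-\beta t}m$ is bounded above and below. Define
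\[
 \tL_\tau=\e^{-(\tau-\beta)t}\,\tL\,\e^{(\tau-\beta)t}.
\]

Fix a $\Lambda$-invariant, locally finite partition of unity $\{\eta_i\}\subset C_c^\infty(\R^d)$ with functions of three kinds.
\begin{enumerate}
\item[(a)] For each capsule, one function $\eta_{i(j)}$ equals one near the equator. It is supported in the part of $N_j$ where $\mc K_j$ is the Kelvin transform. All other functions vanish near the equator.
\item[(b)] Some functions are supported in the part of a collar $N_j$ where $|\ev\cdot\nu|\ge c$.
\item[(c)] The others are supported in balls disjoint from $\Gamma$.
\end{enumerate}
We require $\partial_\nu\eta_i=0$ on $\Gamma$, so that multiplication by $\eta_i$ preserves the transmission conditions. To obtain (a) and (b), multiply a partition of unity on $\Gamma/\Lambda$ by a cutoff in the normal variable. In sums of norms, indices are taken modulo translation by $\ev$.

Let $v\in\mc H^1$ satisfy $g:=\tL_\tau v\in\mc L^2$, and put $u=\e^{(\tau-\beta)t}v$. The \emph{unfolded field} is the antiperiodic function
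\begin{equation}\label{eq:V}
 V=\sum_iV_i,\qquad V_i=\e^{-\tau t}m\bigl(\eta_iu+k_j\mc K_j(\eta_iu)\bigr)=\bar m\eta_iv+Z_i .
\end{equation}
Here $N_j$ is the collar associated with $\eta_i$, and the reflected term $Z_i$ is absent in case (c). The collar or ball carrying $V_i$ meets no other interface. On this set, $m/m_j$, or $m$ in case (c), is therefore a step function of $t$. By Lemma~\ref{lem:reflect},
\begin{equation}\label{eq:step}
 V_i=h_i(t)V_i^0,\qquad c\le h_i\le C,
\end{equation}
where $h_i$ is a constant multiple of that step function and a translate of $V_i^0$ has the form required in Lemma~\ref{lem:local}. The parameter in that lemma is $\rho=\rho_j$ in case (a), and $\rho=0$ otherwise. Set $f_i=P_\tau V_i^0$ and
\[
 \mc N=\|g\|+\|v\|_1 .
\]

\begin{lemma}\label{lem:global}
For $0<r\le1$, we have
\begin{gather}
 \sum_i\|f_i\|^2\le C\mc N^2,\qquad \|v\|\le C\|V\|,\label{eq:g1}\\
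 \bigl\||v|_\tau\bigr\|_{L^2(\Gamma^r)}\le Cr^{1/8}\mc N,\label{eq:g2}\\
 \|P_\tau V\|\le C\|g\|+C\tau^{-1/32}\mc N.\label{eq:g3}
\end{gather}
\end{lemma}

\begin{proof}
Let $O_i=\supp\eta_i$. We first show that
\begin{equation}\label{eq:Z}
 \|P_\tau Z_i\|\le C\|g\|_{L^2(O_i)}+C\bigl\|\e^{-c\tau|t-t^*|}|v|_\tau\bigr\|_{L^2(O_i\cap N_j^\downarrow)}.
\end{equation}
Put $\phi=\eta_iu$. The function $P_\tau Z_i=\bar mk_j\e^{-(\tau-\beta)t}\Delta\mc K_j\phi$ is supported in $N_j^\uparrow$. Away from $\Gamma$,
\[
 |\phi|+|\nabla\phi|\le C\e^{(\tau-\beta)t}|v|_\tau,\qquad |\Delta\phi|\le C\e^{(\tau-\beta)t}(|g|+|v|_\tau).
\]
In case (a), \eqref{eq:Z} follows from \eqref{eq:kelvin} and the change of variables $x\mapsto x^*$. In case (b), the differential of this map is orthogonal on $\Gamma_j$, so
\[
 |\Delta\mc K_j\phi|(x)\le C\bigl(|\Delta\phi|+|\phi|+|\nabla\phi|+\dist(\cdot,\Gamma_j)|\nabla^2\phi|\bigr)(x^*).
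\]
Only the last term needs a further argument. On $N_j^\downarrow$, let $\varrho=\dist(\cdot,\Gamma_j)\e^{-(\tau-\beta)t^*}$. Since $\varrho$ vanishes on $\Gamma_j$, two integrations by parts give
\[
 \|\varrho\nabla^2\phi\|\le C\|\varrho\Delta\phi\|+C\bigl\||\nabla\varrho||\nabla\phi|\bigr\|\qquad\text{in }L^2(N_j^\downarrow).
\]
On $O_i$ the distance to $\Gamma_j$ is comparable to $|t-t^*|$. Hence $\varrho+|\nabla\varrho|\le C\e^{-(\tau-\beta)t-c\tau|t-t^*|}$, and \eqref{eq:Z} follows.

Since $|P_\tau(\bar m\eta_iv)|\le C(|g|+|v|_\tau)$ and the $O_i$ have bounded overlap, \eqref{eq:Z} gives the first bound in \eqref{eq:g1}. Each vertical line meets a bounded number of the supports per period. Thus \eqref{eq:loc1} implies
\begin{equation}\label{eq:L4}
 \bigl\||V|_\tau\bigr\|_{L^2_yL^4_t}\le C\mc N .
\end{equation}

Outside $\bigcup_jN_j^\uparrow$ we have $V=\bar mv$. On $N_j^\uparrow$ we have $Z_i=\bar mk_j\e^{-(\tau-\beta)(t-t^*)}\mc K_j(\eta_iv)$. The exponential is at most one there, and $x^*\in N_j^\downarrow$. Therefore, on $N_j^\uparrow$,
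\[
 |v|(x)\le C|V|(x)+C|V|(x^*),\qquad |v|_\tau(x)\le C|V|_\tau(x)+C|V|_\tau(x^*).
\]
This proves the second bound in \eqref{eq:g1}. A vertical line meets $\Gamma^{Cr}$ in a set of length at most $Cr^{1/2}$ per period. H\"older's inequality in $t$ and \eqref{eq:L4} now give \eqref{eq:g2}.

Finally, $P_\tau V=\bar mg/a+\sum_iP_\tau Z_i$. By \eqref{eq:height}, on each vertical line $|t-t^*|\ge c\tau^{-1/2}$ outside a set of length $C\tau^{-1/8}$ per period. The weight in \eqref{eq:Z} thus has $L^4_t$ norm at most $C\tau^{-1/32}$. Since $|v|_\tau\le C|V|_\tau$ on $N_j^\downarrow$, \eqref{eq:g3} follows from \eqref{eq:Z} and \eqref{eq:L4}.
\end{proof}

\section{The estimate at complex quasimomentum}\label{sec:estimate}

By \eqref{eq:loc2}, the unfolded field has horizontal frequency close to $\tau$. Near the frequency $\tau\theta$, with $|\theta|=1$, the operator $P_\tau/2\tau$ is close to a Cauchy--Riemann operator in the planes spanned by $\ev$ and $\theta$. The equatorial discs cut these planes along horizontal slits. Section~\ref{sec:planar} treats the resulting planar problem, and Section~\ref{sec:crystal} makes the reduction precise.

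\subsection{A planar model}\label{sec:planar}

\begin{lemma}\label{lem:planar}
Consider finitely many heights $t_j\in[0,1)$, numbers $c_j\in[c_0,1]$ with $c_0>0$, and intervals $I_j\subset J_j$. Assume that $|J_j|\le N_0$ and that each unit interval meets at most $N_0$ of the $J_j$. Let $W(t,s)$ be antiperiodic in $t$, vanish for large $|s|$, and belong to $H^1$ in each strip between the lines $t\in t_j+\Z$. Suppose that, for some $\vartheta\in\R$,
\[
 (\partial_t+\ii\partial_s-\vartheta)W=G
\]
in the strips, and that at each height $t_*\in\{t_j\}$,
\[
 W_--W_+\prod_{j:\,t_j=t_*,\ s\in I_j}c_j=\sum_{j:\,t_j=t_*}\gamma_j,\qquad \supp\gamma_j\subset J_j .
\]
Then $\|W\|^2\le C\|G\|^2+C\sum_j\|\gamma_j\|_{L^{4/3}}^2$, where $C$ depends only on $c_0$ and $N_0$.
\end{lemma}

\begin{proof}
After multiplication by $\e^{\ii\vartheta s}$, we may assume that $\vartheta=0$. Put $z=t+\ii s$ and
\[
 \varphi(z)=-\frac12\sum_j\log c_j\int_{I_j}\cot\pi(z-t_j-\ii s')\dd s'.
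\]
This function is periodic in $t$ and holomorphic off the slits $(t_j+\Z)\times I_j$. Each slit contributes $-\log c_j$ to the jump $\varphi_+-\varphi_-$. The function
\[
 \operatorname{Re}\cot\pi z=\frac{\sin2\pi t}{\cosh2\pi s-\cos2\pi t}
\]
has $L^1$ norm at most $C\e^{-|l|}$ on $l\le s\le l+1$, uniformly in $t$. Because the numbers $\log c_j$ are real, it follows that $|\operatorname{Re}\varphi|\le C$. In the sense of distributions, over one period,
\[
 (\partial_t+\ii\partial_s)(\e^{-\varphi}W)=\e^{-\varphi}G-\sum_j\e^{-\varphi_-}\gamma_j\,\delta(t-t_j).
\]
The antiperiodic fundamental solution of $\partial_t+\ii\partial_s$ is $1/(2\sin\pi z)$. Hence
\[
 |W|\le C\,|\sin\pi z|^{-1}*\Bigl(|G|+\sum_j|\gamma_j|\,\delta(t-t_j)\Bigr).
\]
Split the kernel into its restrictions to $l\le s<l+1$, $l\in\Z$. The $l$th piece has norm at most $C\e^{-|l|}$ in $L^1$ and in $L^2_tL^{4/3}_s$, since $\||z|^{-1}\|_{L^{4/3}_s}=C|t|^{-1/4}$. For fixed $l$, its convolutions with the terms $|\gamma_j|\delta(t-t_j)$ have supports with bounded overlap. Young's inequalities $L^1*L^2\subset L^2$ and $L^{4/3}*L^{4/3}\subset L^2$, followed by summation over $l$, give the result.
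\end{proof}

\subsection{The crystal}\label{sec:crystal}

By \eqref{eq:trace}, the operator $B\tau^2-\tL_\tau$ is coercive on $\mc H^1$ for a large fixed constant $B$. By the Lax--Milgram lemma it is an isomorphism onto the dual space, and
\begin{equation}\label{eq:coercive}
 \|v\|_1\le C\|(B\tau^2-\tL_\tau)v\|_{-1}.
\end{equation}

\begin{proposition}\label{prop:main}
For all sufficiently large $\tau$, every $v\in\mc H^1$ with $\tL_\tau v\in\mc L^2$ satisfies $\|v\|_1\le C\|\tL_\tau v\|$.
\end{proposition}

\begin{proof}
We may assume that $v$ vanishes for large $|y|$. Indeed, multiply $v$ by the sum of the $\eta_i$ whose supports meet $\{|y|\le l\}$. As $l\to\infty$, these products tend to $v$ in $\mc H^1$, and their images tend to $\tL_\tau v$ in $\mc L^2$.

We use the notation of Section~\ref{sec:field} and put $F=2\tau V+\partial_tV$ and $F_i^0=2\tau V_i^0+\partial_tV_i^0$. Only finitely many capsules per period meet the support of $V$, and $V$ is in $H^2$ between their equatorial planes. By \eqref{eq:loc1}, \eqref{eq:loc2} and \eqref{eq:g1},
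\begin{equation}\label{eq:F}
 \|F\|+\tau^{1/2}\|\partial_tV\|\le C\mc N .
\end{equation}

\medskip\noindent\textbf{Step 1: Wave packets.}
Fix a Schwartz function $\chi$ on $\R^n$ with $\|\chi\|=1$ whose inverse Fourier transform is supported in the unit ball. Set
\[
 \sigma=\tau^{1/8},\qquad M=\tau^{1/4},\qquad
 \Theta_\xi=\sigma^{-n/2}\chi\Bigl(\frac{D_y-\xi}{\sigma}\Bigr),\qquad
 \Sigma=\{\xi:||\xi|-\tau|\le2M\}.
\]
The convolution kernel of $\Theta_\xi$ is supported in $|y|\le1/\sigma$. Plancherel's theorem gives $\int\|\Theta_\xi h\|^2\dd\xi=\|h\|^2$, and also
\begin{equation}\label{eq:symbol}
 \int_\Omega\|\mathfrak b(\xi,D_y)\Theta_\xi h\|^2\dd\xi\le CA^2\|h\|^2
 \quad\text{if }|\mathfrak b(\xi,\xi')|\le A\Bigl(1+\frac{|\xi'-\xi|}\sigma\Bigr)^4\text{ for }\xi\in\Omega .
\end{equation}
In particular, one may take $A=\tau^{-1/2}$ if $|\mathfrak b|\le1$ and $\mathfrak b$ vanishes for $|\xi'-\xi|<M$. The functions $\Theta_\xi F_i^0$ have supports with bounded overlap. Therefore \eqref{eq:loc1}, \eqref{eq:loc2} and \eqref{eq:g1} give
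\begin{equation}\label{eq:off}
 \int_{\R^n\setminus\Sigma}\|\Theta_\xi F\|^2\dd\xi
 \le C\sum_i\bigl(\|\one_{|X|>M}F_i^0\|^2+\tau^{-1}\|F_i^0\|^2\bigr)\le C\tau^{-1/4}\mc N^2 .
\end{equation}

\medskip\noindent\textbf{Step 2: The equation between the planes.}
Let $Y(\xi)=(|\xi|^2-\tau^2)/2\tau$. Then $\partial_tF=P_\tau V+Y(D_y)(F-\partial_tV)$. For $\xi\in\Sigma$, put $\theta=\xi/|\xi|$, $\vartheta=Y(\xi)-|\xi|$ and $W_\xi=\Theta_\xi F$. We obtain
\[
 G_\xi:=(\partial_t+\ii\theta\cdot\nabla_y-\vartheta)W_\xi
 =\Theta_\xi P_\tau V+\bigl(Y(D_y)-\theta\cdot D_y-\vartheta\bigr)\Theta_\xi F-Y(D_y)\Theta_\xi\partial_tV .
\]
The symbol
\[
 Y(\xi')-\theta\cdot\xi'-\vartheta=\frac{|\xi|-\tau}{\tau}\,\theta\cdot(\xi'-\xi)+\frac{|\xi'-\xi|^2}{2\tau}
\]
satisfies the condition in \eqref{eq:symbol} on $\Sigma$ with $A=CM\sigma/\tau$. The symbol $Y(\xi')$ satisfies it with $A=CM$. By \eqref{eq:g3} and \eqref{eq:F},
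\begin{equation}\label{eq:G}
 \int_\Sigma\|G_\xi\|^2\dd\xi\le C\|g\|^2+C\tau^{-1/16}\mc N^2 .
\end{equation}

\medskip\noindent\textbf{Step 3: The jumps.}
For each capsule, let $\mathfrak c_j(y)=1-\rho_j^2\one_{|y-y_j|<R_j}$. This is the ratio of the lower to the upper trace of $m_j$ at $t=t_j$. On an equatorial plane $t=t_*$, let $\mathfrak c$ be the product of the $\mathfrak c_j$ with $t_j=t_*$. The jumps of the step functions in \eqref{eq:step} come from the factors $m_j$. Hence the only terms that contribute to $F_--\mathfrak cF_+$ are those of kind (a) with equator in this plane:
\[
 F_--\mathfrak cF_+=\sum_{j:\,t_j=t_*}\Phi_j,\qquad
 \Phi_j=h_{i(j),-}\bigl(F^0_{i(j),-}-\mathfrak c_jF^0_{i(j),+}\bigr).
\]

Fix a small $r>0$ and let $\tau$ be so large that $1/\sigma<r$. Let $A_j=\{||y-y_j|-R_j|<2r\}$. Choose, periodically in $j$, smooth functions $\zeta_j$ that vanish near $|y-y_j|=R_j$ and equal one where $||y-y_j|-R_j|\ge r$.

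If $y$ lies in none of the sets $A_j$ with $t_j=t_*$, then on the ball of radius $1/\sigma$ about $y$ the function $\mathfrak c$ is constant and the corresponding $\zeta_j$ equal one. At such points,
\[
 W_{\xi,-}-\mathfrak cW_{\xi,+}=\sum_{j:\,t_j=t_*}\Theta_\xi(\zeta_j\Phi_j).
\]
If $y\in A_j$ and $r$ is small, only the term $i(j)$ contributes to $W_{\xi,\pm}(y)$. On the whole plane we therefore have $W_{\xi,-}-\mathfrak cW_{\xi,+}=\sum_{t_j=t_*}\gamma_{j,\xi}$, with
\begin{equation}\label{eq:gamma}
 |\gamma_{j,\xi}|\le|\Theta_\xi(\zeta_j\Phi_j)|+C\one_{A_j}\bigl(|\Theta_\xi F^0_{i(j),+}|+|\Theta_\xi F^0_{i(j),-}|\bigr).
\end{equation}
Splitting $\zeta_j\Phi_j$ at $|X|=\sqrt\tau$ and using \eqref{eq:loc1}, \eqref{eq:loc3} and \eqref{eq:symbol}, we get
\begin{equation}\label{eq:Phi}
 \int_\Sigma\|\Theta_\xi(\zeta_j\Phi_j)\|^2\dd\xi\le C_r\tau^{-1}\|f_{i(j)}\|^2 .
\end{equation}

\medskip\noindent\textbf{Step 4: Restriction to planes.}
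For $\xi\in\Sigma$ and almost every $y_0\perp\theta$, apply Lemma~\ref{lem:planar} to $W_\xi(t,y_0+s\theta)$. Here $c_j=1-\rho_j^2$. The interval $I_j$ is the intersection of the line with the disc $|y-y_j|<R_j$, and $J_j$ is its intersection with a fixed larger disc containing $\supp\gamma_{j,\xi}$. By periodicity, $c_0$ and $N_0$ do not depend on the line.

Every line meets $A_j$ in a set of length at most $Cr^{1/2}$. On the line, H\"older's inequality thus gives $\|\one_{A_j}h\|_{L^{4/3}}\le Cr^{1/8}\|h\|_{L^2}$. Integrate the conclusion of Lemma~\ref{lem:planar} over $y_0$ and $\xi$. By \eqref{eq:G}--\eqref{eq:Phi}, \eqref{eq:loc1} and \eqref{eq:g1},
\[
 \int_\Sigma\|W_\xi\|^2\dd\xi\le C\|g\|^2+\bigl(Cr^{1/4}+C_r\tau^{-1/16}\bigr)\mc N^2 .
\]
By \eqref{eq:off}, the same bound holds for $\|F\|^2$. On the other hand, \eqref{eq:coercive}, \eqref{eq:g1} and \eqref{eq:F} give
\[
 \mc N\le C\|g\|+C\tau\|v\|\le C\|g\|+C\tau\|V\|\le C\|g\|+C\|F\|+C\tau^{-1/2}\mc N .
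\]
Hence $\mc N\le C\|g\|+(Cr^{1/8}+C_r\tau^{-1/32})\mc N$. Choosing first $r$ small and then $\tau$ large completes the proof.
\end{proof}

We now return to the physical operator and to general admissible coefficients.

\begin{theorem}\label{thm:estimate}
Let $a$ be admissible. There are $C,\tau_0>0$ such that, for all $\tau\ge\tau_0$, $1/\tau\le r\le1$ and $v\in\mc H^1$,
\begin{equation}\label{eq:main}
 \|v\|_1+r^{-1/8}\bigl\||v|_\tau\bigr\|_{L^2(\Gamma^r)}\le C\tau\|L_\tau v\|_{-1}.
\end{equation}
\end{theorem}

\begin{proof}
Write $a=b^2a_0$ and form $\tL_\tau$ with $a_0$. Given $v$, solve $(B\tau^2-\tL_\tau)v'=\tL_\tau v$. By \eqref{eq:coercive}, $\|v'\|_1\le C\|\tL_\tau v\|_{-1}$. Moreover, $\tL_\tau(v+v')=B\tau^2v'$ has $L^2$ norm at most $C\tau\|\tL_\tau v\|_{-1}$. Apply Proposition~\ref{prop:main} and \eqref{eq:g2} to $v+v'$. This proves \eqref{eq:main} with $\tL_\tau$ in place of $L_\tau$, for $\tau^{-2}\le r\le1$. Replacing $\tau$ by $\tau+\beta$ changes the norms by bounded factors, so \eqref{eq:main} also holds for $\tL_{\tau+\beta}$.

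The Liouville identity
\[
 \nabla\cdot(a\nabla u)=b\nabla\cdot\bigl(a_0\nabla(bu)\bigr)-bu\,\nabla\cdot(a_0\nabla b)
\]
shows that $\tL_{\tau+\beta}(bv)=b^{-1}L_\tau v+(\phi_1+\phi_2\delta_\Gamma)bv$, with bounded functions $\phi_1,\phi_2$ independent of $\tau$. By \eqref{eq:trace} and the estimate just proved, with $r=1/\tau$,
\[
 \|(\phi_1+\phi_2\delta_\Gamma)bv\|_{-1}
 \le C\tau^{-2}\|bv\|_1+C\tau^{-1}\bigl\||bv|_\tau\bigr\|_{L^2(\Gamma^{1/\tau})}
 \le C\tau^{-1/8}\|\tL_{\tau+\beta}(bv)\|_{-1}.
\]
For large $\tau$, it follows that $\|\tL_{\tau+\beta}(bv)\|_{-1}\le C\|L_\tau v\|_{-1}$. Since $|v|_\tau\le C|bv|_\tau$, this proves \eqref{eq:main}.
\end{proof}

\section{Absolute continuity}\label{sec:ac}

The acoustic result needs only the first term in \eqref{eq:main}.

\begin{theorem}[Acoustic crystals]\label{thm:acoustic}
Let $d\ge3$, let $a$ be admissible, and let $w$ be measurable, periodic, and bounded above and below by positive constants. Then the spectrum of $-w^{-1}\nabla\cdot a\nabla$ is purely absolutely continuous. In particular, the crystals of Example~\ref{ex:res} have no flat band, for any lattice, any arrangement of the balls, and any contrasts.
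\end{theorem}

\begin{proof}
Otherwise, let $\lambda$ and $v\ne0$ be given by Proposition~\ref{prop:floquet}(i). For $\tau\ge\tau_0$, Theorem~\ref{thm:estimate} gives
\[
 \|v\|_1\le C\tau\|\lambda wv\|_{-1}\le C\lambda\|v\|\le C\lambda\tau^{-1}\|v\|_1 .
\]
This is impossible for large $\tau$.
\end{proof}

For the Maxwell system, we write each field as a gradient up to an error of order $1/\tau$. The scalar estimate loses a factor $\tau$, so this alone is not enough. The missing gain comes from the second term in \eqref{eq:main} near the interfaces, and from the equations away from them.

\begin{theorem}[Photonic crystals]\label{thm:maxwell}
Let $d=3$, and let $\varepsilon$ and $\mu$ be admissible for the same interface $\Gamma$. Then the Maxwell operator has purely absolutely continuous spectrum on the space of fields with $\nabla\cdot(\varepsilon E)=\nabla\cdot(\mu H)=0$.
\end{theorem}

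\begin{proof}
Otherwise, Proposition~\ref{prop:floquet}(ii) gives $\omega\ne0$ and, for each $\tau$, a solution of \eqref{eq:maxwell} with $\|E\|+\|H\|=1$. Constants may now depend on $\omega$.

\medskip\noindent\textbf{Step 1: Scalar potentials.}
Let $T=(\partial_t+\tau)^{-1}$, so that $Th(x)=\int_0^\infty\e^{-\tau s}h(x-s\ev)\dd s$. This operator commutes with derivatives and has norm at most $1/\tau$ on $\mc L^2$. Put
\[
 \phi=T(\ev\cdot E),\qquad J=\ii\omega\mu\,\ev\times H .
\]
The identity $\ev\times(\nabla_\tau\times E)=\nabla_\tau(\ev\cdot E)-(\partial_t+\tau)E$ gives $\nabla_\tau\phi=E+TJ$. In particular, $\phi\in\mc H^1$. Since $\nabla_\tau\cdot(\varepsilon E)=0$,
\begin{equation}\label{eq:potential}
 \nabla_\tau\cdot(\varepsilon\nabla_\tau\phi)=\nabla_\tau\cdot(\varepsilon TJ).
\end{equation}
The right-hand side has norm at most $C/\tau$ in $\|\cdot\|_{-1}$. Fix $r\in(0,1)$ and let $\tau\ge1/r$. Theorem~\ref{thm:estimate} with $a=\varepsilon$ gives $\|E\|_{L^2(\Gamma^r)}\le Cr^{1/8}$. The system is invariant under $(E,H,\varepsilon,\mu)\mapsto(H,-E,\mu,\varepsilon)$, so also
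\begin{equation}\label{eq:H}
 \|H\|_{L^2(\Gamma^r)}\le Cr^{1/8}.
\end{equation}

\medskip\noindent\textbf{Step 2: An improved bound for the source.}
Let $0\le\zeta\le1$ be smooth and periodic, equal to one on $\Gamma^{r/2}$ and supported in $\Gamma^r$. With $J'=(1-\zeta)J$, write
\[
 \varepsilon TJ=\varepsilon T(\zeta J)+[\varepsilon,T]J'+T(\varepsilon J').
\]
By \eqref{eq:H}, the first term has $L^2$ norm at most $Cr^{1/8}/\tau$. For $x\notin\Gamma^{r/2}$ and $s>0$, we have $|\varepsilon(x+s\ev)-\varepsilon(x)|\le C_rs$. The second term thus has $L^2$ norm at most $C_r/\tau^2$. For the third term, the function $\psi=(1-\zeta)\varepsilon\mu$ is $C^1$, and
\[
 \nabla_\tau\cdot(\psi\,\ev\times H)=\nabla\psi\cdot(\ev\times H)-\psi\,\ev\cdot(\nabla_\tau\times H).
\]
By \eqref{eq:maxwell}, this has $L^2$ norm at most $C_r$. Hence $\|\nabla_\tau\cdot T(\varepsilon J')\|_{-1}\le C_r/\tau^2$.

Applying Theorem~\ref{thm:estimate} to \eqref{eq:potential} once more, we obtain
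\[
 \|E\|\le\|\phi\|_1+\|TJ\|\le Cr^{1/8}+C_r/\tau .
\]
The same bound holds for $H$. For small $r$ and then large $\tau$, this contradicts $\|E\|+\|H\|=1$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that crystals of spheres, capsules and corrugated layers have no bound states at nonzero frequency, for sound or for light. In these media, a constant eigenvalue of a quasiperiodic capacitance matrix never corresponds to an exactly flat band, however small the contrast parameter is. The argument gives no lower bound for the bandwidths, and its constants are not uniform as $|\rho_j|\to1$. In particular, it does not cover perfectly hard or soft obstacles.

The problem remains open for resonators of general shape and for spheres that touch. The geometry of the equatorial belt enters the proof twice. Its spherical form provides the exact reflection used in Lemma~\ref{lem:local}. The fact that it is horizontal makes the slits in Lemma~\ref{lem:planar} orthogonal to the period, which keeps the integrating factor bounded. A treatment of general interfaces would have to replace both steps.

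\end{document}
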